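# Higher stability of symplectic curves for $b^+=1$, and its failure for $b^+>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dorfmeister, Li and Wu proved that when $b^+=1$, a configuration of smooth symplectic curves survives, up to smooth isotopy, every deformation of the symplectic form after which its areas are positive. We extend this to curves with arbitrary singularities and prove the corresponding uniqueness theorem. We then show that the whole space of symplectic representatives is stable in an explicit range of homotopy groups, and that the same holds for symplectomorphism groups. For arbitrary $b^+$ we prove a version in which the cohomology class is corrected in $b^+-1$ directions. Finally, we show that stability up to isotopy fails for every value $b^+\ge2$.

## 1. Introduction

Throughout, $M$ is a closed connected 4-manifold and $\mathrm{Diff}_0$ is the identity component of its diffeomorphism group. We identify $H_2(M;\mathbb R)$ with $H^2(M;\mathbb R)$, and $K$ denotes the canonical class.

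A *$J$-curve* is a compact set $V$ of finite area, without isolated points, which outside a finite set is an oriented surface whose oriented tangent planes are $J$-complex lines. Equivalently, it is a finite union of images of simple $J$-holomorphic maps from closed connected Riemann surfaces. These images are its irreducible *components*. A *negative curve* is an irreducible curve $C$ with $C^2<0$.

### 1.1. Previous results

The main theorem of [DLW] is the following.

> Let $b^+(M)=1$. Let $V$ be a $J$-curve for an $\omega$-compatible $J$, with embedded components and no triple points. If $\omega'$ is deformation equivalent to $\omega$ and positive on each component, then $V$ is smoothly isotopic to such a configuration for $\omega'$.

The strongest related results that I know are these.

* When $b^+=1$, cohomologous deformation equivalent forms are isotopic [Mc2, LL]. McDuff and Opshtein [MO] proved this relative to a normal crossing divisor in blow-ups of rational and ruled manifolds. They suggested that it should extend to all manifolds with $b^+=1$.
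* Stability of homotopy groups of symplectomorphism groups was proved for rational surfaces with $\chi\le12$ by Anjos, Li, Li and Pinsonnault [ALLP], using Zhang's Nakai–Moishezon theorem for those surfaces [Zh]. There are also results for ruled surfaces [AM, Mc3, Bu] and for small blow-ups of $\mathbb{CP}^2$ [AKP].

### 1.2. New results

**Theorem A.** *Let $b^+(M)=1$, let $\omega$ tame $J$, and let $V$ be any $J$-curve. Let $\omega'$ be deformation equivalent to $\omega$ and positive on each component of $V$.*

1. *There is $\phi\in\mathrm{Diff}_0$ such that $\phi(V)$ is holomorphic for an $\omega'$-compatible structure, and $\phi^*\omega'$ tames a structure equal to $J$ near $V$.*
2. *If $[\omega']$ is positive on all negative $J$-curves, then $\phi^*\omega'$ can be chosen to tame $J$ itself. One isotopy then works for all $J$-curves at once.*
3. *Let $(\omega_t,J_t)$ be any path of tame pairs such that $V$ is a $J_t$-curve for all $t$ and $[\omega_0]=[\omega_1]$. Then there is such a path with the same endpoints and constant cohomology class. If $V$ is smooth, $\omega_0$ and $\omega_1$ are related by an isotopy preserving $V$.*

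The theorem of [DLW] says that if one space of surfaces is nonempty, then so is another. Our main result compares the spaces themselves. Define:

* $\mathcal S_\omega(V)$, for smooth $V$: the space of $\omega$-symplectic surfaces smoothly isotopic to $V$ as oriented surfaces;
* $\mathcal R_\omega(V)$, for any $V$: the space of pairs $(\phi,J)$ such that $\phi\in\mathrm{Diff}_0$, $\omega$ tames $J$, and $\phi(V)$ is a $J$-curve;
* $\mathcal G_\omega=\mathrm{Symp}(M,\omega)\cap\mathrm{Diff}_0$.

For an irreducible curve $C$ of arithmetic genus $p_a=1+\frac12(C^2+K\cdot C)$, put
$$\delta(C)=K\cdot C-C^2=2(p_a-1-C^2).$$
Given deformation equivalent forms $\omega,\omega'$, consider the negative curves of all structures tamed by forms in their deformation class. Let $n=n(\omega,\omega')$ be the least $\delta(C)$ among those curves for which exactly one of $\omega(C)$, $\omega'(C)$ is positive. Put $n=\infty$ if there are none. We will see that always $n\in\{2,4,6,\dots,\infty\}$.

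**Theorem B.** *Under the hypotheses of Theorem A, let $X_\omega$ be $\mathcal S_\omega(V)$, $\mathcal R_\omega(V)$ or $\mathcal G_\omega$. There is a space $F$ with $(n-2)$-connected maps*
$$X_\omega\longleftarrow F\longrightarrow X_{\omega'} .$$
*In particular $\pi_i(X_\omega)\cong\pi_i(X_{\omega'})$ for $i\le n-3$, at corresponding base points. If $n=\infty$, the two spaces are weakly homotopy equivalent.*

Here a map is $k$-connected if it is bijective on $\pi_i$ for $i<k$ and onto for $i=k$. Some consequences and comments follow.

* The weakest case, $n=2$, already gives the nonemptiness statement.
* If no $(-2)$-sphere and no $(-1)$-curve of arithmetic genus one separates the two forms, then $n\ge4$. The *symplectic* isotopy classes of surfaces smoothly isotopic to $V$ are then in bijection.
* A curve with $\delta(C)\le i+2$ has $C^2\ge-2-i/2$. So each $\pi_i$ can change only at a locally finite set of hyperplanes in the positive cone.
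* The range is sharp for $\mathcal G_\omega$. On $S^2\times S^2$ with area ratios $3/2$ and $5/2$ we have $n=6$, and the groups $\pi_4\otimes\mathbb Q$ differ [AM].

The next two theorems concern the hypothesis $b^+=1$.

**Theorem C.** *Let $b^+(M)$ be arbitrary, let $\omega$ tame $J$, and let $V$ be a $J$-curve. Let $\mathcal N$ consist of the classes of the negative components of $V$ and of the symplectic $(-1)$-spheres. Let $Q\subset H^2(M;\mathbb R)$ be a positive definite subspace of dimension $b^+-1$, orthogonal to $[\omega]$ and to $\mathcal N$.*

*Suppose $a\in Q^\perp$ is positive on $\mathcal N$, with $a^2>0$ and $a\cdot[\omega]>0$. Then some class in $a+Q$ contains a symplectic form $\sigma$ such that $\omega$ and $\sigma$ tame a common structure for which $V$ is holomorphic.*

**Theorem D.** *For every $b\ge2$ there are a closed 4-manifold with $b^+=b$, a path of symplectic forms from $\omega$ to $\omega'$, and an embedded $\omega$-symplectic torus $V$ whose area is constant along the path, such that no surface smoothly isotopic to $V$ is $\omega'$-symplectic. Moreover, on these manifolds one cannot replace $a+Q$ by $a$ in Theorem C.*

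For $b=3$ the manifold is $T^4$. Theorem D concerns the isotopy conclusion of [DLW]. I do not decide whether some homologous configuration always exists when $b^+>1$.

### 1.3. Method and credit

The proofs of Theorems A–C use neither inflation nor Seiberg–Witten theory. They rest on a Nakai–Moishezon type criterion, Theorem 3.1, proved by Sullivan duality [Su].

The analytic strategy for that criterion is due to the OpenAI preprints [O1, O2]. It consists of an angular estimate, closedness of density-weighted currents, and the theorems of Preiss and Rivière–Tian. In [O2] it gives a taming criterion for structures defined by a pair of closed forms, with $b^+=3$. Related decompositions and criteria, in a setting that includes $b^+=1$, appear in [TWZZ, WWZ].

I therefore regard Sections 2 and 3 as tools, and claim novelty for Theorems A–D. The tools are proved in full, using a Thom form and boundary rectifiability for the two main steps, so nothing below depends on those four papers. The comparison of homotopy fibres in Section 5 follows an idea of Kronheimer and McDuff [Mc3].

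### 1.4. Standard facts

We use the following; see [MS, We, Mc1].

**(F1)** Distinct irreducible $J$-curves meet in a finite set and have nonnegative intersection number. The geometric genus satisfies $g\le p_a$, with equality exactly for embedded curves.

**(F2)** Let $J_t$ be a smooth $k$-parameter family of structures, and let $U\subset M$ be open. After an arbitrarily small perturbation that changes nothing outside $U$, the parametrized moduli space of simple curves meeting $U$ is a manifold of dimension $k+2g-2-2K\cdot C$. By (F1) this is at most $k-\delta(C)$. So all such curves have $\delta(C)\le k$.

**(F3)** The class of a symplectic $(-1)$-sphere has positive area for every deformation equivalent form.

By (F1), a negative curve has $\delta\ge2$ unless it is an embedded $(-1)$-sphere. With (F3) this gives $n(\omega,\omega')\ge2$.

## 2. Positive cycles

Fix $J$ and a Hermitian metric, and write $|x-y|$ for distance in $M$. Let $\pi:\Lambda\to M$ be the bundle of complex tangent lines, with a Riemannian distance $|\ell-m|$. We identify a line $\ell$ with its unit bivector $e\wedge Je$.

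A *positive cycle* is a finite Borel measure $\lambda\ge0$ on $\Lambda$ whose current $T(\alpha)=\int\alpha(\ell)\,d\lambda$ vanishes on exact forms. It has a homology class $[\lambda]$ and a mass measure $\mu=\pi_*\lambda$. A $J$-curve $\Gamma$ defines a positive cycle $\lambda_\Gamma$. In the estimates below, $r$ is small, and the constants $c,C>0$ are independent of $r$ and of the points.

**Lemma 2.1.** *We have $\mu(B_r(x))\le Cr^2$, and the density $\nu(x)=\lim_{r\to0}\mu(B_r(x))/\pi r^2$ exists at every $x$.*

*Proof.* Use normal coordinates at $x$, with radius $\rho$. Let $J_0$ and $F_0$ be the constant complex structure and fundamental form given by their values at $x$. Let $\beta=\frac12\iota_{\rho\partial_\rho}F_0$, so that $d\beta=F_0$.

On a $J_0$-complex line, $F_0=1$ and $0\le d\rho\wedge\beta\le\rho/2$. Hence on $J$-complex lines,
$$F_0\ge1-C\rho,\qquad d\rho\wedge\beta\le(1+C\rho)\rho/2.$$
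Let $\chi$ be a nonincreasing cutoff, equal to $1$ near $0$ and supported in $[0,1)$. Put $I(r)=\int\chi(\rho/r)\,d\mu$. The identity $T(d(\chi(\rho/r)\beta))=0$ gives
$$(1-Cr)I(r)\le\tfrac12(1+Cr)\,rI'(r).$$
So $e^{4Cr}r^{-2}I(r)$ is nondecreasing. Letting $\chi\uparrow1_{[0,1)}$ shows the same for $e^{4Cr}r^{-2}\mu(B_r(x))$. Both claims follow. ∎

**Lemma 2.2.** *For positive cycles $\lambda,\lambda'$,*
$$[\lambda]\cdot[\lambda']\ \ge\ \frac c{r^4}\iint_{|\pi\ell-\pi m|<r}|\ell-m|^2\,d\lambda(\ell)\,d\lambda'(m)\ -\ \frac C{r^2}\int\mu'(B_{2r}(x))\,d\mu(x).$$

*Proof.* Take the Mathai–Quillen Gaussian Thom form of $TM$ [MQ]. Pull it back by $v\mapsto v/\sqrt{4-|v|^2}$ and extend by zero. This gives a Thom form $U$ supported in $|v|\le2$. For the Levi-Civita splitting, $U$ has components only of vertical degree $4$, $2$ and $0$. The first is $\kappa(|v|)\,\mathrm{vol}$, with $\kappa>0$ on $[0,2)$.

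Let $\Phi_r$ be the pullback of $U$ by $(x,y)\mapsto r^{-1}\exp_x^{-1}y$. It is a closed form on $M\times M$ dual to the diagonal, so
$$[\lambda]\cdot[\lambda']=\iint\Phi_r(\ell\wedge m)\,d\lambda\,d\lambda'.$$
Let $\ell,m$ lie over $x,y$ with $|x-y|<2r$. The vertical derivative of $\exp_x^{-1}y$ is $A(\xi,\eta)=P\eta-\xi+O(r)$, where $P$ is parallel transport. Therefore
$$\Phi_r(\ell\wedge m)=r^{-4}\kappa(|x-y|/r)\det(A|_{\ell\oplus m})+O(r^{-2}).$$

The plane $Pm$ is within $O(r)$ of a complex line $m_1\subset T_xM$. So, in orthonormal frames, $A|_{\ell\oplus m}$ is within $\varepsilon=Cr$ of the complex linear map $A_0(\xi,\eta)=\eta-\xi$ on $\ell\oplus m_1$. The real singular values of $A_0$ are $s_1,s_1,s_2,s_2$, where $1\le s_1\le\sqrt2$ and $s=s_1s_2$ is the sine of the angle between $\ell$ and $m_1$.

If $\varepsilon\le s_2/2$, the determinant stays positive and each singular value decreases by at most half. Thus $\det A\ge s^2/16$. Otherwise $s\le3\varepsilon$ and $|\det A|\le C\varepsilon^2$. Since $|\ell-m|\le C(s+r)$, in both cases
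$$\det(A|_{\ell\oplus m})\ge c|\ell-m|^2-Cr^2.$$
Integrating proves the lemma. ∎

Lemma 2.1 and dominated convergence give two consequences:
$$\iint_{|\pi\ell-\pi m|<r}|\ell-m|^2\,d\lambda\,d\lambda\le Cr^4,\tag{1}$$
$$[\lambda]\cdot[\lambda']\ge0\quad\text{if the density of }\mu'\text{ vanishes }\mu\text{-almost everywhere}.\tag{2}$$

We now need three theorems of geometric measure theory. To apply the first two, embed $M$ isometrically in Euclidean space; this does not change densities.

* **Preiss [Pr].** A Radon measure whose 2-density exists and is positive and finite almost everywhere is 2-rectifiable.
* **Boundary rectifiability [Si, Theorem 30.3].** If an integer rectifiable current has boundary of finite mass, then that boundary is integer rectifiable.
* **Rivière–Tian [RT].** A closed integer rectifiable 2-current with positively oriented $J$-complex tangent planes is a $J$-curve with positive integer multiplicities, provided $J$ locally admits compatible symplectic forms. This proviso always holds in dimension four [Le].

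**Proposition 2.3.** *Let $\lambda$ be a positive cycle and $\lambda_0$ its restriction over $\{\nu=0\}$. Then*
$$\lambda=\lambda_0+\sum_i c_i\lambda_{C_i}$$
*for at most countably many distinct irreducible $J$-curves $C_i$ and constants $c_i>0$. Moreover $\lambda_0$ is a positive cycle, $[\lambda_0]^2\ge0$, and $[\lambda_0]\cdot C_i\ge0$.*

*Proof.* Put $E=\{\nu>0\}$.

*Step 1: rectifiability.* By differentiation of measures, $\mu|_E$ has density $\nu$ at almost every point of $E$. By Preiss, $\mu|_E=\nu\,\mathcal H^2|_{E'}$ for a rectifiable set $E'\subset E$.

Disintegrate $\lambda=\int\lambda_x\,d\mu(x)$, and put $\tau(x)=\int\ell\,d\lambda_x(\ell)$. At $\mu$-almost every $x\in E$, the rescalings of $T$ converge to the closed current $\nu(x)\tau(x)\mathcal H^2|_\Pi$, where $\Pi$ is the approximate tangent plane.

Test this current on $d(uh\,dy_j)$, with $u$ a linear function vanishing on $\Pi$ and $h$ compactly supported. We get $\iota_{du}\tau(x)=0$, so $\tau(x)\in\bigwedge^2\Pi$. Hence
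$$\iint\ell\wedge m\,d\lambda_x\,d\lambda_x=\tau(x)\wedge\tau(x)=0.$$
Distinct complex lines have positive wedge product. So $\lambda_x$ is a point mass, located at $\Pi$. Consequently, for $t>0$,
$$S_t=\nu^{-1}1_{\{\nu>t\}}T$$
is a rectifiable current of multiplicity one, with positively oriented complex tangent planes.

*Step 2: a chain rule for $\nu$.* Put
$$\nu_r(x)=r^{-2}\int\chi(|x-y|/r)\,d\mu(y),$$
with $\chi$ as in Lemma 2.1, multiplied by a constant so that $\int_{\mathbb R^2}\chi(|z|)\,dz=1$. The functions $\nu_r$ are smooth and uniformly bounded, and they converge pointwise to $\nu$.

Let $\ell$ lie over $x$ and let $e\in\ell$ be a unit vector. Take normal coordinates at $x$ with $\partial_1=e$ and $\partial_2=Je$ at the origin, and put $h(y)=\chi(|y|/r)$. The first variation of distance gives
$$d\nu_r(e)=-r^{-2}\int\partial_1h\,d\mu.$$
We also have $T(dh\wedge dy_2)=0$ and $(dh\wedge dy_2)(m)=\partial_1h+O(|\ell-m|/r)$. Thus
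$$|d\nu_r(e)|\le Cr^{-3}\int_{\pi^{-1}B_r(x)}|\ell-m|\,d\lambda(m).$$

Put $W_r(\ell)=d\nu_r(e)Je-d\nu_r(Je)e$, so that $(d\nu_r\wedge\beta)(\ell)=\beta(W_r)$ for every 1-form $\beta$. By Cauchy–Schwarz, Lemma 2.1 and (1), the fields $W_r$ are bounded in $L^2(\lambda)$. Take a weak limit along a sequence $r\to0$, and let $W\in L^2(\mu;TM)$ be its fibre average. Passing to the limit in $T(d(f(\nu_r)\beta))=0$ gives
$$T(f(\nu)\,d\beta)=-\int f'(\nu)\,\beta(W)\,d\mu\qquad(f\in C^1(\mathbb R)).\tag{3}$$

*Step 3: $W=0$ on $E$.* Disintegrate $\mu=\int\mu_t\,d(\nu_*\mu)(t)$, with $\mu_t$ concentrated on $\{\nu=t\}$. Let $w(t)\,dt$ be the absolutely continuous part of $\nu_*\mu$. Apply (3) with $f(0)=0$ and $f'\in C_c(0,\infty)$. This gives an equality of measures on $(0,\infty)$:
$$T(1_{\{\nu>t\}}d\beta)\,dt=-\Big(\int\beta(W)\,d\mu_t\Big)\,d(\nu_*\mu)(t).$$
Compare absolutely continuous parts, for a countable $C^1$-dense set of forms $\beta$. For almost every $t$, the boundary of $1_{\{\nu>t\}}T$ is then the finite measure $-w(t)W\mu_t$.

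By bounded approximation of $f'$, formula (3) also holds for $f(s)=(s^{-1}-t^{-1})1_{\{s>t\}}$, with $f'(s)=-s^{-2}1_{\{s>t\}}$. So for almost every $t$,
$$\partial S_t=\nu^{-2}1_{\{\nu>t\}}W\mu-t^{-1}w(t)W\mu_t .$$
This has finite mass. By boundary rectifiability it is concentrated on a countably 1-rectifiable set. Such a set is $\mu$-null, by Lemma 2.1. The two terms on the right are concentrated on disjoint sets, so the first vanishes. Letting $t\to0$ gives $W=0$ almost everywhere on $E$.

*Step 4: conclusion.* By (3), the current $f(\nu)T$ is closed whenever $f\in C^1$ vanishes near $0$. By bounded convergence, every $S_t$ is closed. By Rivière–Tian, $S_t$ is a finite sum of distinct irreducible curves.

These collections increase as $t$ decreases. Let $\{C_i\}$ be their union. For each $i$ and $t$, either $\nu>t$ almost everywhere on $C_i$ or $\nu\le t$ almost everywhere on $C_i$, according to whether $C_i$ occurs in $S_t$. So $\nu$ is almost everywhere a constant $c_i>0$ on $C_i$.

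This proves the decomposition. The sum converges in mass, so $\lambda_0$ is closed. The densities of $\lambda_0$ and $c_i\lambda_{C_i}$ are at most $\nu$, which vanishes almost everywhere for $\pi_*\lambda_0$. The two inequalities now follow from (2). ∎

## 3. The taming criterion

**Theorem 3.1.** *Let $\omega$ be a symplectic form taming $J$. Let $Q$ be a positive definite subspace of dimension $b^+-1$, orthogonal to $[\omega]$ and to all negative $J$-curves. Suppose $a\in Q^\perp$ satisfies $a^2>0$, $a\cdot[\omega]>0$, and $a\cdot C>0$ for all negative $J$-curves $C$. Then some class in $a+Q$ contains a symplectic form taming $J$.*

When $b^+=1$ we have $Q=0$, so $a$ itself is a taming class.

*Proof.* Regard 2-forms as continuous functions on $\Lambda$. Suppose the conclusion fails. Then the affine space of closed forms with class in $a+Q$ misses the open cone of positive functions. The Hahn–Banach and Riesz theorems give a nonzero measure $\lambda\ge0$ that is nonpositive on this affine space. It must annihilate the directions of that space. So $\lambda$ is a positive cycle with
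$$[\lambda]\in Q^\perp,\qquad a\cdot[\lambda]\le0 .$$

Using Proposition 2.3, write
$$\lambda=\lambda'+\sum_{C_i^2<0}c_i\lambda_{C_i},\qquad \lambda'=\lambda_0+\sum_{C_i^2\ge0}c_i\lambda_{C_i}.$$
Then $[\lambda']\in Q^\perp$. Also $[\lambda']^2\ge0$, by Proposition 2.3 and (F1).

If $\lambda'\ne0$, then $[\omega]\cdot[\lambda']>0$. The space $Q^\perp$ has signature $(1,b^-)$, so the light cone lemma gives $a\cdot[\lambda']>0$. Each negative curve also pairs positively with $a$. Since $\lambda\neq0$, we get $a\cdot[\lambda]>0$, a contradiction. ∎

**Proof of Theorem C.** Apply (F2) with $k=0$ and $U=M\setminus V$. We obtain an $\omega$-tame $J_1$ for which $V$ is holomorphic and every negative curve is a component of $V$ or an embedded $(-1)$-sphere. Apply Theorem 3.1 to $J_1$. ∎

## 4. Proof of Theorem A

In this section and the next, $b^+=1$. Fix a deformation class $\Omega$ of symplectic forms, and let $\Omega_a\subset\Omega$ be the forms of class $a$. Let $\mathcal A$ and $\mathcal A_a$ be the sets of structures tamed by some form in $\Omega$ and in $\Omega_a$, respectively. These sets are open and $\mathrm{Diff}_0$-invariant.

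By convexity, every symplectic form taming some $J\in\mathcal A$ lies in $\Omega$. The classes of forms in $\Omega$ lie in one component of the positive cone. So if $\Omega_a\neq\emptyset$, Theorem 3.1 gives
$$\mathcal A_a=\{J\in\mathcal A:\ a\cdot C>0\text{ for every negative }J\text{-curve }C\}.\tag{4}$$

Let $\mathcal J_V$ be the set of structures for which $V$, with its orientation, is a curve. We allow $V=\emptyset$.

**Proposition 4.1.** *Suppose $\Omega_a\ne\emptyset$ and $a$ is positive on the components of $V$. Let $\mathcal U\subset\mathcal A$ be open. Suppose that $\delta(C)\ge n$ for every negative curve $C$ of a structure in $\mathcal U$ with $a\cdot C\le0$. Then the inclusion*
$$\mathcal U\cap\mathcal J_V\cap\mathcal A_a\subset\mathcal U\cap\mathcal J_V$$
*is $(n-1)$-connected. The hypothesis on $\delta$ always holds with $n=2$.*

*Proof.* The last sentence follows from (F3).

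Let $k\le n-1$. Let $J_t$, $t\in D^k$, be a continuous family in $\mathcal U\cap\mathcal J_V$, with $J_t\in\mathcal A_a$ on $\partial D^k$. We must deform it into $\mathcal A_a$ as a map of pairs.

For an endomorphism $B$ near a complex structure, $R(B)=B(-B^2)^{-1/2}$ is a complex structure preserving every $B$-invariant subspace. Also $R(J)=J$ for every complex structure $J$. For a fine smooth partition of unity $\{\chi_i\}$, the family $R(\sum\chi_i(t)J_{t_i})$ is therefore a smooth approximation to $J_t$ inside $\mathcal J_V$. Perturb it by (F2) with $U=M\setminus V$, and call the result $J'_t$.

If the approximations are close enough, the homotopy $R((1-s)J_t+sJ_t')$ stays in $\mathcal U\cap\mathcal J_V$. Over $\partial D^k$ it also stays in $\mathcal A_a$.

A negative $J'_t$-curve $C$ with $a\cdot C\le0$ cannot be a component of $V$, so it would meet $U$. This would give $n\le\delta(C)\le k$, which is impossible. By (4), $J'_t\in\mathcal A_a$ for all $t$. ∎

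**Proof of A(3).** Take $\Omega$ to be the deformation class of $\omega_0$, and put $a=[\omega_0]$. Apply Proposition 4.1 with $\mathcal U=\mathcal A$ and $n=2$. It shows that $J_0$ and $J_1$ are joined by a path $J_t'$ in $\mathcal J_V\cap\mathcal A_a$.

Taming is open in $J$ and convex in the form. So a partition of unity in $t$ gives a smooth path $\sigma_t\in\Omega_a$ taming $J'_t$, with $\sigma_0=\omega_0$ and $\sigma_1=\omega_1$.

Moser's theorem gives an isotopy $f_t$ with $f_t^*\sigma_t=\omega_0$. If $V$ is smooth, the surfaces $f_t^{-1}(V)$ are $\omega_0$-symplectic. By symplectic isotopy extension they equal $g_t(V)$ for an $\omega_0$-symplectic isotopy $g_t$. Then $f_tg_t$ is the required isotopy. ∎

The case $V=\emptyset$ recovers the known fact that
$$\Omega_a\text{ is a single }\mathrm{Diff}_0\text{-orbit}.\tag{5}$$

**Proof of A(1) and A(2).** Put $a'=[\omega']$.

*Claim: $V$ has a compact neighbourhood $N$ such that every $J$-curve contained in $N$ pairs positively with $a'$.*

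Suppose not. Take curves in shrinking neighbourhoods that pair nonpositively with $a'$, and normalize their measures to mass one. A subsequence converges to a nonzero positive cycle $\lambda$, supported over $V$, with $a'\cdot[\lambda]\le0$.

The set $V\cap\{\nu=0\}$ has finite $\mathcal H^2$-measure, and $\mu$ has density zero on it. So it is $\mu$-null [Si, Theorem 3.2]. By Proposition 2.3, $\lambda$ is a positive combination of components of $V$. Hence $a'\cdot[\lambda]>0$, a contradiction. This proves the claim.

Now apply (F2) with $k=0$ and $U=M\setminus N$. We obtain an $\omega$-tame $J_1$ equal to $J$ on $N$. Each negative $J_1$-curve lies in $N$ or is an embedded $(-1)$-sphere. By the claim, (F3) and (4), some $\sigma\in\Omega_{a'}$ tames $J_1$. In case (2), we take $J_1=J$ and use (4) directly.

Next we make $\sigma$ compatible with $J_1$ near each singular point $p$ of $V$. Choose a $J_1$-compatible symplectic form $\sigma_p$ near $p$ [Le]. Write $\sigma_p-\sigma=d\beta$ with $|\beta|\le C\rho$, where $\rho$ is the distance to $p$. Let $\chi$ be a logarithmic cutoff, equal to $1$ near $p$, with $|d\chi|\le\varepsilon/\rho$. Then
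$$\sigma+d(\chi\beta)=(1-\chi)\sigma+\chi\sigma_p+O(\varepsilon).$$
For small $\varepsilon$ this form tames $J_1$, and it is compatible with $J_1$ near $p$. Replace $\sigma$ by it.

Along the smooth part of $V$ we have the symplectic splitting $TV\oplus TV^{\perp_\sigma}$. The structure $J_1$ preserves this splitting near the singular points. Spaces of compatible linear structures are contractible. So the germs of $J_1$ at the singular points extend to a $\sigma$-compatible structure $J_2$ on $M$ preserving $TV$.

By (5), $\sigma=\phi^*\omega'$ for some $\phi\in\mathrm{Diff}_0$. Then $\phi^*\omega'$ tames $J_1$, and $\phi(V)$ is holomorphic for the $\omega'$-compatible structure $\phi_*J_2$. ∎

## 5. Proof of Theorem B

Put $a=[\omega]$, $a'=[\omega']$ and $\mathcal A_{aa'}=\mathcal A_a\cap\mathcal A_{a'}$.

Let $Z$ be a metrizable $\mathrm{Diff}_0$-space with a continuous equivariant map $j:Z\to\mathcal A$. Write
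$$Z_a=j^{-1}\mathcal A_a,\qquad Z_{aa'}=j^{-1}\mathcal A_{aa'},\qquad Z_\omega=\{z:\omega\text{ tames }j(z)\}.$$

**Lemma 5.1.** *The space $\mathcal A_a$ is path connected, and $Z_\omega$ is weakly equivalent to the homotopy fibre of $Z_a\to\mathcal A_a$.*

*Proof.* Let $\widetilde Z=\{(\sigma,z)\in\Omega_a\times Z:\sigma\text{ tames }j(z)\}$, and define $\widetilde{\mathcal A}$ in the same way. The projections $\widetilde Z\to Z_a$ and $\widetilde{\mathcal A}\to\mathcal A_a$ have convex fibres. They have sections, by partitions of unity. So they are homotopy equivalences.

By (5) and Moser's construction, $\mathrm{Diff}_0$ acts transitively on $\Omega_a$ with local sections. Hence $\widetilde Z\to\Omega_a$ and $\widetilde{\mathcal A}\to\Omega_a$ are fibre bundles. The first has fibre $Z_\omega$. The second has as its fibre the contractible space of $\omega$-tame structures. Thus the map $Z_a\to\mathcal A_a$ is weakly equivalent to the bundle $\widetilde Z\to\Omega_a$. ∎

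**Lemma 5.2.** *Suppose the inclusions of $Z_{aa'}$ in $Z_a$ and in $Z_{a'}$ are $(n-1)$-connected. Then some space has $(n-2)$-connected maps to both $Z_\omega$ and $Z_{\omega'}$.*

*Proof.* Apply Proposition 4.1 to the class $a'$, with $\mathcal U=\mathcal A_a$ and $V=\emptyset$. It shows that $\mathcal A_{aa'}\subset\mathcal A_a$ is $(n-1)$-connected. Choose a base point in $\mathcal A_{aa'}$, and consider
$$F=\mathrm{hofib}(Z_{aa'}\to\mathcal A_{aa'})\longrightarrow\mathrm{hofib}(Z_{aa'}\to\mathcal A_a)\longrightarrow\mathrm{hofib}(Z_a\to\mathcal A_a).$$

The first map is the fibre inclusion of a homotopy fibration over $\mathrm{hofib}(\mathcal A_{aa'}\to\mathcal A_a)$. That base is $(n-2)$-connected, so the first map is $(n-2)$-connected. The second map is a homotopy base change of $Z_{aa'}\subset Z_a$, so it is $(n-1)$-connected.

The same argument applies with $a$ and $a'$ exchanged, and with the same $F$. Replace $F$ by a CW approximation and apply Lemma 5.1. ∎

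It remains to choose $Z$ in each of the three cases.

*The space $\mathcal R_\omega(V)$.* Let
$$Z=\{(\phi,J)\in\mathrm{Diff}_0\times\mathcal A:\phi(V)\text{ is a }J\text{-curve}\},\qquad j(\phi,J)=J.$$
Then $Z_\omega=\mathcal R_\omega(V)$. The map $(\phi,J)\mapsto(\phi,\phi^*J)$ identifies the pair $(Z_a,Z_{aa'})$ with
$$\mathrm{Diff}_0\times(\mathcal A_a\cap\mathcal J_V,\ \mathcal A_{aa'}\cap\mathcal J_V),$$
and similarly for $a'$. So Proposition 4.1 gives the hypothesis of Lemma 5.2.

*The space $\mathcal S_\omega(V)$.* Let $Z$ consist of the pairs $(V',J)$ where $J\in\mathcal A$ and $V'$ is a smooth $J$-curve isotopic to $V$. By isotopy extension, any family $V'_t$ over a disc has the form $\phi_t(V)$. Pulling back by $\phi_t$ reduces the hypothesis of Lemma 5.2 to Proposition 4.1.

The forgetful map $Z_\omega\to\mathcal S_\omega(V)$ is a Serre fibration, by symplectic isotopy extension. To identify its fibre over $V'$, fix a compatible structure $J_0$ preserving $TV'$. The Cayley transform identifies the fibre with the convex set
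$$\{S:\ SJ_0=-J_0S,\ \|S\|<1,\ S(TV')\subset TV'\}.$$
So $Z_\omega\to\mathcal S_\omega(V)$ is a weak equivalence.

*The group $\mathcal G_\omega$.* Fix $J_0\in\mathcal A_{aa'}$. Let $Z=\mathrm{Diff}_0$ and $j(\phi)=\phi_*J_0$. Then $Z_a=Z_{a'}=Z_{aa'}=Z$, so Lemma 5.2 applies. The map $\phi\mapsto\phi^*\omega$ makes $Z_\omega$ a bundle with fibre $\mathcal G_\omega$ over the convex set of forms in $\Omega_a$ taming $J_0$. So $Z_\omega$ is weakly equivalent to $\mathcal G_\omega$.

This proves Theorem B. ∎

## 6. Proof of Theorem D

We use three results on 3-manifolds.

* **Friedl–Vidussi [FV].** Let $Y$ be a closed oriented 3-manifold. The Künneth component in $H^1(Y;\mathbb R)$ of any symplectic class on $S^1\times Y$ lies in the open cone over a fibred face of the Thurston norm ball.
* **[EN, Theorem 4.2].** A fibred class of an irreducible 3-manifold restricts to a fibred class on each side of a separating incompressible torus.
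* **Thurston [Th1, Th2].** A pseudo-Anosov mapping torus is hyperbolic, and every nonzero integral class on it has Thurston norm at least $1$.

### The manifold and the forms

Let $\Sigma$ be a closed surface of genus $g=\lfloor b/2\rfloor\ge1$, with area form $\eta$. Let $A\subset\Sigma$ be a nonseparating annulus. If $b$ is odd, let $h$ be the identity of $\Sigma$. If $b$ is even, let $h$ be an area-preserving Dehn twist supported in a parallel annulus disjoint from $A$.

The mapping torus $Y$ of $h$ has $b_1(Y)=b$. So $M=S^1\times Y$ has $b^+=b$. Let $t:Y\to\mathbb R/\mathbb Z$ be the fibration, and let $\theta\in\mathbb R/\mathbb Z$ be the coordinate on $S^1$.

Choose $u:A\to[0,1]$ equal to $0$ near one boundary circle and to $1$ near the other. The form $\psi=du$, extended by zero, is closed and $h$-invariant. Both $\psi$ and $\eta$ therefore descend to $Y$, and $[\psi]$ is a nonzero integral class. Put
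$$\varphi_s=dt+s\psi,\qquad\omega_s=\eta+d\theta\wedge\varphi_s .$$
Since $\eta\wedge\psi=0$, we have $\omega_s^2=2\eta\wedge d\theta\wedge dt$. So every $\omega_s$ is symplectic.

The map $(x,t)\mapsto(x,t+u(x))$ on $A\times S^1$ extends by the identity to a diffeomorphism of $Y$. It pulls $\varphi_s$ back to $\varphi_{s+1}$. Hence for each integer $N$, the class $[\varphi_N]$ is primitive and its kernel in $\pi_1Y$ is a surface group of genus $g$.

### The torus

**Lemma 6.1.** *There is a knot $\gamma\subset Y$, positively transverse to the fibres, with hyperbolic complement and*
$$\int_\gamma dt=2,\qquad\int_\gamma\psi=0.$$

*Proof.* Start with any connected closed 2-strand braid, meeting a fibre in $\{p_1,p_2\}$. We may insert a pure braid that pushes $p_1$ around a loop $w\subset\Sigma\setminus\{p_2\}$. This changes $\int_\gamma\psi$ by $\int_w\psi$, which can be any integer. So we may assume $\int_\gamma\psi=0$. Let $\hat h$ be the monodromy of the complement, a mapping class of $\Sigma\setminus\{p_1,p_2\}$.

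Let $H$ be the commutator subgroup of the point-pushing group $\pi_1(\Sigma\setminus\{p_2\},p_1)$. Inserting braids from $H$ multiplies $\hat h$ on either side by elements of $H$, and does not change $\int_\gamma\psi$.

The group $H$ is nonabelian free, and it is normal in the pure mapping class group. So it contains a pseudo-Anosov element $f$ [Iv, Chapter 7]. Let $f^\pm$ be the fixed points of $f$ on the boundary of the curve graph. The stabilizer of $f^-$ is virtually cyclic, so some $k\in H$ satisfies $k\hat h(f^+)\ne f^-$.

By north–south dynamics on the hyperbolic curve graph [MM], the element $k\hat hf^m$ is loxodromic for large $m$, hence pseudo-Anosov. Take the corresponding braid. ∎

Let $V=S^1\times\gamma$. This is an $\omega_0$-symplectic torus of square zero, and $\int_V\omega_s=2$ for all $s$.

**Proposition 6.2.** *Let $N>4g$ be an integer. No symplectic form on $M$ whose class has Künneth component $[\varphi_N]$ makes $V$ symplectic.*

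*Proof.* Suppose $\sigma$ is such a form. Let $X$ be the exterior of $\gamma$, and choose a longitude on $\partial X$. Form $\widehat Y=X\cup X$ by gluing longitude to longitude and meridian to reversed meridian.

Then $S^1\times\widehat Y$ is a symplectic sum of two copies of $(M,V,\sigma)$. By [Go, Theorem 1.4] it has a symplectic form equal to $\sigma$ away from the gluing region. The Künneth component $\Phi$ of this form restricts to $[\varphi_N]$ on $X$.

By Friedl–Vidussi, $\Phi$ lies in an open fibred cone. The classes restricting to $[\varphi_N]$ on $X$ form a rational affine subspace, so this cone contains a rational class with that restriction. Since $X$ is hyperbolic, $\widehat Y$ is irreducible and $\partial X$ is incompressible in it. Hence $[\varphi_N]|_X$ is a fibred class.

This class takes the value $0$ on the meridian and $2$ on the longitude. So its fibre is bounded by two meridians, and the fibration extends over $Y$. The closed fibre has fundamental group $\ker[\varphi_N]$, so it has genus $g$. The fibre in $X$ therefore has Euler characteristic $-2g$. The same is true of the fibre of $[\varphi_0]|_X$.

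For the Thurston norm of $X$ we obtain
$$N\|\psi\|\le\|\varphi_N\|+\|\varphi_0\|\le4g .$$
But $[\psi]|_X\ne0$, because $H_1(X)\to H_1(Y)$ is onto. So $\|\psi\|\ge1$, contradicting $N>4g$. ∎

Take $\omega=\omega_0$ and $\omega'=\omega_N$ with $N>4g$. If $\phi(V)$ were $\omega'$-symplectic for some $\phi\in\mathrm{Diff}_0$, then $\phi^*\omega'$ would contradict Proposition 6.2. This proves the first statement of Theorem D.

For the second, put $a=[2\eta+d\theta\wedge\varphi_N]$ and $v=\int_\Sigma\eta$. Then
$$[\omega]^2=2v,\qquad a\cdot[\omega]=3v,\qquad a^2=4v.$$
So $a$ and $[\omega]$ span a plane of signature $(1,1)$. Its orthogonal complement contains a positive definite subspace $Q$ of dimension $b-1$.

The set $\mathcal N$ is empty, because $M$ is aspherical and $V^2=0$. Thus the hypotheses of Theorem C hold. By Proposition 6.2, no symplectic form in the class $a$ itself makes $V$ symplectic. ∎
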